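\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lab}{lab}

\title[The Poisson boundary beyond finite entropy]{The Poisson boundary of discrete subgroups of semisimple Lie groups beyond finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Furstenberg boundary is the Poisson boundary of a random walk on a Zariski-dense discrete subgroup of a semisimple Lie group under hypotheses that allow infinite entropy. They are met by every measure of finite entropy, by every measure with finite logarithmic moment, and by every measure for which a step longer than $R$ has probability $o(\log\log\log R/\log R)$. This rate is optimal: on free groups the conclusion can fail when the tail is at most an arbitrarily small constant multiple of $\log\log\log R/\log R$.
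\end{abstract}

\maketitle

\section{Introduction}

A bounded harmonic function on the hyperbolic plane is the Poisson integral of its boundary values on the circle. Furstenberg \cite{Fur63} showed that such a formula also holds for random walks on groups. If $\mu$ is a probability measure whose support generates a countable group $\Gamma$ as a semigroup, there is a $\Gamma$-space $(X,\lambda)$, the \emph{Poisson boundary}, such that every bounded $\mu$-harmonic function on $\Gamma$ has the form
$$h(g)=\int_X f\,dg\lambda$$
for a unique $f\in L^\infty(X,\lambda)$. This space records everything about the walk $w_n=g_1\cdots g_n$, with independent increments of law $\mu$, that remains visible at infinity. When the walk converges to a geometric boundary, one asks whether its limit point already carries all of this information.

Suppose that $\Gamma$ is a discrete, Zariski-dense subgroup of a semisimple Lie group $G$. The geometric boundary is then the \emph{Furstenberg boundary} $G/P$, where $P$ is a minimal parabolic subgroup. By Guivarc'h and Raugi \cite{GR85}, the walk has a limit point in $G/P$ however heavy the tail of $\mu$ may be. Ledrappier \cite{Led85} and Kaimanovich \cite{Kai85} identified $G/P$ with the Poisson boundary for measures with finite first moment. Kaimanovich \cite{Kai00} did so for measures that have both finite entropy and finite logarithmic moment. Recently Chawla, Forghani, Frisch and Tiozzo proved that finite entropy alone is enough, first for hyperbolic groups \cite{CFFT22} and then in the present setting \cite{CFFT25}.

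Much less is known when the entropy is infinite, since the usual entropy theory breaks down \cite{Kai24}. Some hypothesis is needed: Chawla and Frisch \cite{CF25} constructed a measure on the free group whose Poisson boundary is strictly larger than the geometric one (see also \cite{Zha26}). In the positive direction there are results for free \emph{semigroups}, where the walk never backtracks. There a finite logarithmic moment suffices, by work of Forghani and Kaimanovich that was extended by Forghani and Tiozzo; see \cite{FT19}.

In this paper we carry the identification past finite entropy, and we find the tail decay at which it stops being true. Let $o$ be the base point of the symmetric space of $G$, and put $\ell(g):=\dist(o,g.o)$. For a finite set $S\subseteq G$, let $|g|_S$ be the word length with respect to $S\cup S^{-1}$, with $|g|_S=\infty$ if $g\notin\langle S\rangle$.

\begin{theorem}\label{T:intro}
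Let $\Gamma$ be a discrete, Zariski-dense subgroup of a connected semisimple Lie group $G$ with finite center and no compact factors. Let $\mu$ be a probability measure whose support generates $\Gamma$ as a semigroup. Assume that one of the following holds.
\begin{itemize}
\item[(A)] For some finite set $S\subseteq\Gamma$,
$$\sum_{g}\mu(g)\,\min\Big\{\log\frac1{\mu(g)},\ \log(1+|g|_S)\Big\}<\infty .$$
\item[(B)] As $R\to\infty$,
$$\mu\{g:\ell(g)>R\}=o\Big(\frac{\log\log\log R}{\log R}\Big).$$
\end{itemize}
Then $G/P$, with the hitting measure $\nu$, is the Poisson boundary of $(\Gamma,\mu)$.
\end{theorem}

Finite entropy implies (A), so Theorem \ref{T:intro} contains the main theorem of \cite{CFFT25}. As in that paper, Zariski density can be weakened; the general statement is Theorem \ref{T:main}. A finite logarithmic moment gives a tail $o(1/\log R)$, so (B) has the following consequence, which to our knowledge is new even for free groups.

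\begin{corollary}\label{C:log}
Let $G$ and $\Gamma$ be as above, and let the support of $\mu$ generate $\Gamma$ as a semigroup. If $\sum_g\mu(g)\log(1+\ell(g))<\infty$, then $(G/P,\nu)$ is the Poisson boundary, whether or not the entropy is finite.
\end{corollary}

Thus either one of the two hypotheses of \cite{Kai00} is sufficient. For a simple example, take two elements of $\Gamma$ generating a free semigroup, and spread a mass proportional to $k^{-2}$ uniformly over the positive words of length $k$. This measure has infinite entropy and finite moments of all orders less than one. Its average with any generating measure of finite entropy has infinite entropy and satisfies (A), and the tail of this average can be arbitrarily heavy.

Our second result shows that the triple logarithm in (B) is the true threshold.

\begin{theorem}\label{T:sharp}
Let $G$ and $\Gamma$ be as in Theorem \ref{T:intro}, and suppose that $\Gamma$ is a nonabelian free group of finite rank. For every $c>0$ there is a probability measure $\mu$, whose support generates $\Gamma$ as a semigroup, such that
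$$\mu\{g:\ell(g)>R\}\le c\,\frac{\log\log\log R}{\log R}\qquad\text{for all large }R,$$
and $(G/P,\nu)$ is not the Poisson boundary of $(\Gamma,\mu)$.
\end{theorem}

Such subgroups exist in every nontrivial $G$, for instance Zariski-dense Schottky groups \cite{Ben97}. The measures of Theorem \ref{T:sharp} integrate $(\log(1+\ell))^p$ for all $p<1$. Hence the logarithm in Corollary \ref{C:log} cannot be replaced by a smaller power of it.

The proof of Theorem \ref{T:intro} has three steps.
\begin{enumerate}
\item For any measure on any countable group, we show that if a $\mu$-boundary is not maximal, then the conditional probability of the position $w_n$ decays exponentially almost surely (Theorem \ref{T:criterion}).
\item With probability at least $1/2$, the limit point and the radial part of $w_n$ determine $w_n$ up to boundedly many choices. So it is enough that the radial part falls infinitely often in prescribed sets of subexponential size (Proposition \ref{P:pin}).
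\item We construct such sets under (A) and under (B).
\end{enumerate}

For finite entropy, step (1) is part of Kaimanovich's conditional entropy criterion \cite{Kai85,Kai00}. A version of that criterion which assumes only finite conditional entropy is used in \cite{CFFT22}. We work with the same Radon--Nikodym cocycles as \cite{KV83,Kai00}, but we apply the ergodic theorem to the logarithm of the \emph{ratio} of two of them. Its negative part is always integrable, so no entropy has to be finite.

Step (2) is a form of Sullivan's shadow lemma. Under (B), step (3) is a classical estimate on the lower envelope of maxima of independent variables, in the spirit of \cite{BN61}. Under (A), we borrow from \cite{CFFT25} the flat joining the forward and backward limit points, the use of return times to it, and the recovery of a displacement in the flat from its radial part. That paper records all the increments of a long excursion, which may now cost infinite entropy. For some increments we record only the word length, and we prove that this leaves only polynomially many possibilities for the radial part of the product (Lemma \ref{L:products}).

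For Theorem \ref{T:sharp} we follow the strategy of Chawla and Frisch \cite{CF25}, which builds on \cite{FHTV19,EK23}. The measure is a mixture of stopped simple random walks, and we exhibit a function that is harmonic for the mixture but not for the simple random walk. The scales in \cite{CF25} are chosen inductively to be large enough, whereas we need them as small as possible. We therefore use different stopping rules, which we obtain by a random coding argument in the manner of Shannon.

\section{Semisimple Lie groups}\label{S:Lie}

Let $G$ be a connected, noncompact, semisimple Lie group with finite center. Fix a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, with maximal compact subgroup $K$, and give $\mathfrak g$ the associated $K$-invariant inner product. Fix a maximal abelian subspace $\fa\subseteq\mathfrak p$ and a Weyl chamber $\fa^+$. Let $\mathfrak n$ and $\bar{\mathfrak n}$ be the sums of the positive and of the negative root spaces. Let $A,N,\bar N$ be the connected subgroups with Lie algebras $\fa,\mathfrak n,\bar{\mathfrak n}$. Let $M$ be the centralizer of $A$ in $K$, let $W$ be the Weyl group, and let $\sigma_0\in W$ be its longest element.

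We identify $\fa$ with $\RR^d$ by an orthonormal basis, and write $\lfloor v\rfloor\in\ZZ^d$ for the coordinatewise integer part of $v\in\fa$.

\subsection{The polar and Bruhat decompositions}
Every $g\in G$ lies in $K\exp(r(g))K$ for a unique $r(g)\in\overline{\fa^+}$, its \emph{radial part}. With $o=K\in G/K$ we have $\ell(g)=\dist(o,g.o)=\|r(g)\|$. We will use the standard inequality \cite[Lemma 2.3]{Kas08}
\begin{equation}\label{E:lip}
\|r(hgh')-r(g)\|\le\ell(h)+\ell(h').
\end{equation}
For $m\in M$ and $v\in\fa$, the radial part of $m\exp v$ belongs to the orbit $Wv$.

Let $P=MAN$. The Furstenberg boundary $B=G/P=K/M$ is the disjoint union of the Bruhat cells $\bar N\sigma P$, $\sigma\in W$, and $\bar n\mapsto\bar nP$ is a homeomorphism from $\bar N$ onto the open cell. A pair in $B\times B$ is \emph{transverse} if it lies in the $G$-orbit of $(P,\sigma_0P)$. The stabilizer of this pair is $MA$. A pair $(b,g\sigma_0P)$ is transverse exactly when $b\in g\bar NP$.

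\subsection{Shadows}
For $b=kP$ with $k\in K$, and for $v\in\fa$, put
$$x(b,v):=k\exp(v).o .$$
This does not depend on the choice of $k$, and $v\mapsto x(b,v)$ is an isometric embedding.

\begin{lemma}\label{L:shadow}
Let $\nu$ be a probability measure on $B$ with $\nu(k\bar NP)=1$ for all $k\in K$. There is $D>0$ such that, for every $g\in G$,
$$\nu\big\{b\in B:\ \dist\big(g.o,\,x(gb,r(g))\big)\le D\big\}\ge\tfrac12 .$$
\end{lemma}

\begin{proof}
Let $V_t=\exp\{X\in\bar{\mathfrak n}:\|X\|<t\}$. The set $V_tP$ is open in $B$, so $k\mapsto\nu(k^{-1}V_tP)$ is lower semicontinuous on $K$. These functions increase to $1$ as $t\to\infty$. By compactness we can fix $t$ such that $\nu(k^{-1}V_tP)>1/2$ for all $k\in K$.

For $a\in\exp\overline{\fa^+}$, the operator $\Ad(a)$ has norm at most $1$ on $\bar{\mathfrak n}$, and $\Ad(a^{-1})$ has norm at most $1$ on $\mathfrak n$. The first fact gives $aV_ta^{-1}\subseteq V_t$. By the Iwasawa decomposition, $V_t\subseteq KC$ for a compact set $C\subseteq AN$. By the second fact, all the sets $a^{-1}C^{-1}a$ lie in one compact set $C'$.

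Write $g=k_1ak_2$ with $k_1,k_2\in K$ and $a=\exp r(g)$. Let $b=k_2^{-1}\bar nP$ with $\bar n\in V_t$, and write $a\bar na^{-1}=kp$ with $k\in K$ and $p\in C$. Then $gb=k_1kP$, so
$$\dist\big(g.o,x(gb,r(g))\big)=\dist(a.o,ka.o)=\ell(a^{-1}ka)=\ell(\bar n\,a^{-1}p^{-1}a).$$
We may take for $D$ the supremum of $\ell$ on $V_tC'$.
\end{proof}

\subsection{Radial parts of products}
If $u$ and $u'$ are very long, cancellation can make $r(uhu')$ vary enormously as $h$ ranges over a word ball. We show that the number of values of its integer part is nevertheless polynomial in the radius of the ball, uniformly in $u$ and $u'$.

\begin{lemma}\label{L:scales}
Let $T\ge1$, let $X\subseteq\ZZ^n\cap[-T,T]^n$, and let $\|\cdot\|$ be a seminorm on $\RR^n$ that is positive on $X$. Then $\lfloor\log\|x\|\rfloor$ takes at most $n\big(2+(n+1)\log(nT)\big)$ values on $X$.
\end{lemma}

\begin{proof}
As long as possible, choose $x_j$ of least seminorm in $X\setminus\operatorname{span}(x_1,\dots,x_{j-1})$. This gives at most $n$ independent vectors, with nondecreasing seminorms. Given $x\in X$, let $j$ be least with $x\in\operatorname{span}(x_1,\dots,x_j)$. Then $\|x\|\ge\|x_j\|$.

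Some $j\times j$ minor of the matrix $(x_1,\dots,x_j)$ is a nonzero integer. By Cramer's rule, the coefficients of $x$ in this basis have absolute value at most $j!\,T^j\le(nT)^n$. Therefore $\|x\|\le(nT)^{n+1}\|x_j\|$. So $\log\|x\|$ lies in one of at most $n$ intervals of length $(n+1)\log(nT)$.
\end{proof}

\begin{lemma}\label{L:products}
For every finite $S\subseteq G$ there is $C\ge1$ with the following property. Fix $k\ge0$, elements $u_0,\dots,u_k\in G$, and integers $R_1,\dots,R_k\ge0$. As each $h_i$ ranges over $\{h:|h|_S\le R_i\}$, the vector
$$\lfloor r(u_0h_1u_1\cdots h_ku_k)\rfloor$$
takes at most $C\prod_{i=1}^k(2+R_i)^C$ values.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Let $\rho_m=\bigwedge^m\Ad$ for $0\le m\le\dim\mathfrak g$. The successive differences of the numbers $\log\|\rho_m(g)\|$ are the logarithms of the singular values of $\Ad(g)$, and these include $\alpha(r(g))$ for every simple root $\alpha$. So once all the integers $\lfloor\log\|\rho_m(g)\|\rfloor$ are known, each $\alpha(r(g))$ is within $1$ of one of $\dim\mathfrak g$ known numbers. The simple roots form a basis of $\fa^*$, so this leaves boundedly many values of $\lfloor r(g)\rfloor$. It therefore suffices to prove the bound for $\lfloor\log\|\rho(\cdot)\|\rfloor$, where $\rho$ is one of the $\rho_m$.

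Write $\rho$ in matrices of size $p$, with matrix units $E_{ab}$. Let $t_1,\dots,t_q$ list all entries of the matrices $\rho(s)$, $s\in S\cup S^{-1}$. Expanding a matrix product shows that if $|h|_S\le R$, then $\rho(h)$ is a linear combination of the $p^2(R+1)^q$ matrices
$$t_1^{e_1}\cdots t_q^{e_q}E_{ab},\qquad 0\le e_1,\dots,e_q\le R,$$
with integer coefficients in $[0,p^R]$. Choose such a coefficient vector $y_i$ for each $h_i$. By multilinearity,
$$\rho(u_0h_1u_1\cdots h_ku_k)=\Psi(y_1\otimes\dots\otimes y_k)$$
for a linear map $\Psi$ that does not depend on the $h_i$. Apply Lemma \ref{L:scales} to the set of tensors that arise, with the seminorm $\|\Psi(\cdot)\|$ and
$$n=\prod_i p^2(R_i+1)^q,\qquad T=p^{R_1+\dots+R_k}.$$
Both $n$ and $\log T$ are bounded by a fixed power of $\prod_i(2+R_i)$, which proves the lemma.
\end{proof}

\section{Random walks, Poisson boundary and entropy}

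In this section $\mu$ is an arbitrary probability measure on a countable group $\Gamma$. Let $(\Omega,\PP)$ be the space of independent increments $(g_n)_{n\ge1}$ of law $\mu$, and let $w_n=g_1\cdots g_n$. The shift $U$ of the increments preserves $\PP$ and is ergodic.

\subsection{Poisson boundary}
The Poisson boundary $(\partial_\mu\Gamma,\nu_\mu)$ is the space of ergodic components of the time shift $(w_n)\mapsto(w_{n+1})$ on sample paths, with the measure induced by $\PP$; see \cite{KV83,Kai00}. A \emph{$\mu$-boundary} $(X,\lambda)$ is an equivariant quotient of it. Write $\zeta\in\partial_\mu\Gamma$ and $\xi\in X$ for the boundary points of the sample path. Thus $\xi$ is a function of $\zeta$, and $(X,\lambda)$ is the Poisson boundary when $\zeta$ is also almost surely a function of $\xi$.

We have $\xi=w_n\cdot(\xi\circ U^n)$, so the law of $\xi$ given $g_1,\dots,g_n$ is $w_n\lambda$. In particular $g\lambda\ll\lambda$ whenever $\mu^{*n}(g)>0$. For $a_1,\dots,a_n\in\supp\mu$, Bayes' formula gives
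\begin{equation}\label{E:bayes}
\PP(g_1=a_1,\dots,g_n=a_n\mid\xi)=\mu(a_1)\cdots\mu(a_n)\,\frac{d\,a_1\cdots a_n\lambda}{d\lambda}(\xi).
\end{equation}
Summing over the words with a given product, we get
\begin{equation}\label{E:pn}
p_n(g\mid\xi):=\PP(w_n=g\mid\xi)=\mu^{*n}(g)\,\frac{dg\lambda}{d\lambda}(\xi).
\end{equation}
The same formulas hold for $\zeta$ and $\nu_\mu$, and define $p_n(g\mid\zeta)$.

\subsection{A criterion without entropy assumptions}

\begin{theorem}\label{T:criterion}
Suppose that the $\mu$-boundary $(X,\lambda)$ is not the Poisson boundary. Then there is $c>0$ such that:
\begin{enumerate}
\item almost surely, $p_n(w_n\mid\xi)\le e^{-2cn}$ for all large $n$;
\item if the sets $T_n(x)\subseteq\Gamma$ depend measurably on $x\in X$ and $\sup_x\#T_n(x)\le e^{cn}$ for all large $n$, then almost surely $w_n\in T_n(\xi)$ for only finitely many $n$.
\end{enumerate}
\end{theorem}

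\begin{proof}
Put
$$D_n=\frac{dw_n\lambda}{d\lambda}(\xi),\qquad D_n'=\frac{dw_n\nu_\mu}{d\nu_\mu}(\zeta).$$
Both are almost surely positive and finite. The chain rule, applied to $w_n\lambda\ll w_{n-1}\lambda\ll\lambda$, gives $D_n=D_{n-1}\cdot D_1\circ U^{n-1}$ almost surely, and likewise for $D'_n$. Define
$$f:=\log\frac{D_1'}{D_1}=\log\frac{p_1(g_1\mid\zeta)}{p_1(g_1\mid\xi)} .$$
By \eqref{E:pn}, and since $p_n(w_n\mid\zeta)\le1$,
\begin{equation}\label{E:ratio}
p_n(w_n\mid\xi)=p_n(w_n\mid\zeta)\,\frac{D_n}{D'_n}\le\exp\Big(-\sum_{i=0}^{n-1}f\circ U^i\Big).
\end{equation}
Conditioning on $\zeta$, which determines $\xi$, we find
$$\EE\,e^{-f}=\EE\sum_{g:\ p_1(g\mid\zeta)>0}p_1(g\mid\xi)\le1 .$$
Now $f\ge1-e^{-f}$, with equality only where $f=0$. Hence the negative part of $f$ is integrable, and either $\EE f\in(0,\infty]$ or $f=0$ almost surely.

Suppose $f=0$ almost surely. Then $D_n=D_n'$ for all $n$. By \eqref{E:bayes}, the conditional laws of $(g_1,\dots,g_n)$ given $\zeta$ and given $\xi$ almost surely agree at every point charged by the first of them. Both are probability measures, so they are equal. Thus $\EE(\,\cdot\mid\zeta)$ and $\EE(\,\cdot\mid\xi)$ agree on cylinder functions, and hence on $L^1(\PP)$. This makes $\zeta$ a function of $\xi$, contrary to our assumption.

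We can therefore choose $c$ with $0<2c<\EE f$. Part (1) follows from \eqref{E:ratio} and the ergodic theorem, applied to $\min(f,t)$ for a large constant $t$. For (2), conditioning on $\xi$ gives
$$\PP\big(w_n\in T_n(\xi)\ \text{ and }\ p_n(w_n\mid\xi)\le e^{-2cn}\big)\le e^{-cn}$$
for large $n$. We conclude by (1) and the Borel--Cantelli lemma.
\end{proof}

\subsection{Entropy}
We will use the Shannon entropy $H$ only for auxiliary random variables with countably many values. Besides subadditivity, we need three elementary facts.
\begin{itemize}
\item[(H1)] If $Y'$ can take at most $n(y)$ values when $Y=y$, then $H(Y')\le H(Y)+\EE\log n(Y)$.
\item[(H2)] If $\pi\ge0$ and $\sum_y\pi(y)\le1$, then $H(Y)\le\EE[-\log\pi(Y)]$.
\item[(H3)] If $H(Y)<\infty$, there is a set $Q$ with $\#Q\le e^{2H(Y)+1}$ and $\PP(Y\in Q)\ge1/2$.
\end{itemize}
For (H3), take the values of probability at least $e^{-2H(Y)-1}$ and use Markov's inequality.

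\begin{lemma}\label{L:abelian}
Let $y_1,y_2,\dots$ be identically distributed random vectors in $\ZZ^d$, not necessarily independent, with $H(y_1)<\infty$. Then $H(y_1+\dots+y_k)=o(k)$.
\end{lemma}

\begin{proof}
Separating the terms of norm at most $L$ from the others gives
$$H(y_1+\dots+y_k)\le d\log(2kL+1)+kH\big(y_1\mathbf 1_{\|y_1\|>L}\big).$$
Since $H(y_1)$ is finite, the last entropy tends to $0$ as $L\to\infty$.
\end{proof}

\section{Random walks on semisimple Lie groups}

Let $G$ be as in Section \ref{S:Lie}, and let $\mu$ be a probability measure on a discrete subgroup $\Gamma<G$.

\begin{definition}
The measure $\mu$ is \emph{contracting} if the semigroup generated by its support contains a sequence $(h_n)$ with $\alpha(r(h_n))\to\infty$ for every positive root $\alpha$. It is \emph{totally irreducible} if no conjugate of the group generated by its support can be covered by finitely many left translates of the sets $\bar N\sigma P\subseteq G$, $\sigma\ne e$.
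\end{definition}

Both properties hold under the standing assumptions of Theorem \ref{T:intro}, by \cite{GM89,GR89}; see \cite[Section 4]{CFFT25}. Both pass to the reflected measure $\check\mu(g)=\mu(g^{-1})$, because $r(g^{-1})=-\sigma_0r(g)$ and $-\sigma_0$ permutes the positive roots.

\begin{theorem}[{\cite[Theorem 2.6]{GR85}}]\label{T:GR}
A totally irreducible, contracting measure $\mu$ has a unique stationary probability measure $\nu$ on $B$, and $\nu(g\bar NP)=1$ for every $g\in G$. Almost surely, $w_n\nu$ converges to a Dirac mass $\delta_Z$.
\end{theorem}

We assume until the end of Section \ref{S:count} that $\mu$ is totally irreducible and contracting. The point $Z$ has law $\nu$, the \emph{hitting measure}, and it makes $(B,\nu)$ a $\mu$-boundary.

Following \cite{CFFT25}, we also run the walk backwards. Extend the increments to an independent sequence $(g_n)_{n\in\ZZ}$, keeping the notation $\PP$ and $U$. Let $\check Z$ be the limit point of the $\check\mu$-walk $g_0^{-1}g_{-1}^{-1}\cdots g_{-n}^{-1}$. Then
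$$(Z,\check Z)\circ U=g_1^{-1}(Z,\check Z).$$
The points $Z$ and $\check Z$ are independent, so by Theorem \ref{T:GR} they are almost surely transverse. A Borel section of $G\to G/MA$ gives a random element $s\in G$ with $(Z,\check Z)=s(P,\sigma_0P)$. Geometrically, $sA.o$ is the flat joining the two limit points.

The element $s^{-1}g_1(s\circ U)$ fixes $(P,\sigma_0P)$, so it lies in $M\exp(v)$ for a unique random vector $v\in\fa$. Put $v_n=\sum_{i=0}^{n-1}v\circ U^i$. Since $M$ commutes with $A$, we have $s^{-1}w_n(s\circ U^n)\in M\exp(v_n)$. By \eqref{E:lip},
\begin{equation}\label{E:flat}
\min_{\sigma\in W}\|r(w_n)-\sigma v_n\|\le\ell(s)+\ell(s\circ U^n).
\end{equation}

\section{The counting argument}\label{S:count}

\subsection{Reduction to the radial part}

\begin{definition}
The measure $\mu$ is \emph{radially subexponential} if for every $\epsilon>0$ there are sets $Q_n\subseteq\ZZ^d$, with $\#Q_n\le e^{\epsilon n}$ for all large $n$, such that
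$$\PP\big(\lfloor r(w_n)\rfloor\in Q_n\text{ for infinitely many }n\big)>0 .$$
\end{definition}

The probability that $\lfloor r(w_n)\rfloor\in Q_n$ is allowed to tend to zero. We need this freedom to reach the threshold in (B).

\begin{proposition}\label{P:pin}
If $\mu$ is radially subexponential, then $(B,\nu)$ is the Poisson boundary.
\end{proposition}

\begin{proof}
Suppose not. Let $c$ be given by Theorem \ref{T:criterion}, choose sets $Q_n$ for $\epsilon=c/2$, and let $D$ be given by Lemma \ref{L:shadow}. For $b\in B$ define
$$T_n(b)=\big\{g\in\Gamma:\ \dist(g.o,x(b,y))\le D+\sqrt d\ \text{ for some }y\in Q_n\big\}.$$
If $g.o$ and $g'.o$ lie in one ball of radius $D+\sqrt d$, then $\ell(g^{-1}g')\le2D+2\sqrt d$. As $\Gamma$ is discrete, only finitely many of its elements are this short. So $\#T_n(b)$ is at most a constant times $\#Q_n$, and hence at most $e^{cn}$ for large $n$.

Consider the events
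$$E_n=\{\lfloor r(w_n)\rfloor\in Q_n\},\qquad F_n=\big\{\dist\big(w_n.o,x(Z,r(w_n))\big)\le D\big\}.$$
On $E_n\cap F_n$ we have $w_n\in T_n(Z)$. Recall that $Z=w_n\cdot(Z\circ U^n)$, where $Z\circ U^n$ has law $\nu$ and is independent of $g_1,\dots,g_n$. Lemma \ref{L:shadow} therefore gives $\PP(F_n\mid g_1,\dots,g_n)\ge1/2$. Splitting according to the first $n\ge m$ for which $E_n$ occurs, we obtain
$$\PP\Big(\bigcup_{n\ge m}(E_n\cap F_n)\Big)\ge\frac12\,\PP\Big(\bigcup_{n\ge m}E_n\Big).$$
Letting $m\to\infty$ shows that, with positive probability, $w_n\in T_n(Z)$ infinitely often. This contradicts Theorem \ref{T:criterion}.
\end{proof}

\subsection{Tail estimates}

\begin{proposition}\label{P:B}
Condition \textup{(B)} implies that $\mu$ is radially subexponential.
\end{proposition}

\begin{proof}
Let $Y_i=\log(1+\ell(g_i))$. Condition (B) says that $\PP(Y_1>t)=o(t^{-1}\log\log t)$. Fix $\epsilon>0$, and put $n_k=2^{k^2}$ and $q_k=\PP(Y_1>\epsilon n_k)$. Then $n_kq_k=o(\log k)$.

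The events $\{Y_i\le\epsilon n_k\text{ for all }n_{k-1}<i\le n_k\}$ are independent. For large $k$ their probabilities are at least $(1-q_k)^{n_k}\ge e^{-2n_kq_k}\ge1/k$, so almost surely infinitely many of them occur. On the other hand, for large $k$,
$$\PP(Y_i>\epsilon n_k\text{ for some }1\le i\le n_{k-1})\le n_{k-1}q_k\le2^{1-2k}\log k,$$
which is summable. Hence almost surely $\max_{1\le i\le n}Y_i\le\epsilon n$ for infinitely many $n$. For these $n$ we have $\|r(w_n)\|\le ne^{\epsilon n}$.

Let $Q_n$ be the set of integer vectors of norm at most $ne^{\epsilon n}+\sqrt d$. Then $\#Q_n\le e^{2d\epsilon n}$ for large $n$. Since $\epsilon$ is arbitrary, the claim follows.
\end{proof}

\subsection{Entropy estimates}

\begin{proposition}\label{P:A}
Condition \textup{(A)} implies that $\mu$ is radially subexponential.
\end{proposition}

\begin{proof}
Choose $L$ such that the event $\mathcal C=\{\ell(s)\le L\}$ has positive probability. On $\mathcal C$, let $\tau=\tau_1<\tau_2<\cdots$ be the successive return times to $\mathcal C$ under $U$. The first return map $U_{\mathcal C}$ preserves $\PP_{\mathcal C}=\PP(\,\cdot\mid\mathcal C)$. All entropies in this proof are taken with respect to $\PP_{\mathcal C}$. For $\psi:\Gamma\to[0,\infty]$, Kac's formula reads
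\begin{equation}\label{E:kac}
\EE_{\mathcal C}\sum_{i=1}^{\tau}\psi(g_i)=\frac{\EE\,\psi(g_1)}{\PP(\mathcal C)} .
\end{equation}

\emph{One excursion.} Let $E$ be the set of $g\in\supp\mu$ with $1/\mu(g)\le1+|g|_S$. Give each $g\in\supp\mu$ a label in the disjoint union $E\sqcup\ZZ_{\ge0}$ by
$$\lab(g)=g\quad\text{if }g\in E,\qquad\lab(g)=|g|_S\quad\text{otherwise}.$$
The word length is finite in the second case. Define weights $\pi(g)=\mu(g)/2$ for $g\in E$ and $\pi(R)=(2+R)^{-2}/2$ for $R\in\ZZ_{\ge0}$. Their sum is at most $1$. By (A), the function $\psi(g)=-\log\pi(\lab(g))$ is $\mu$-integrable.

Let $\Lambda=(\lab(g_1),\dots,\lab(g_\tau))$. The weights $2^{-t}\pi(l_1)\cdots\pi(l_t)$ on nonempty words $(l_1,\dots,l_t)$ of labels have sum at most $1$. By (H2) and \eqref{E:kac},
$$H(\Lambda)\le\EE_{\mathcal C}\sum_{i=1}^\tau\big(\log2+\psi(g_i)\big)<\infty .$$
The word $\Lambda$ determines the increments that lie in $E$ and the word lengths of the others. By Lemma \ref{L:products}, the number of values of $\lfloor r(w_\tau)\rfloor$ compatible with $\Lambda$ is at most
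$$C\prod_{1\le i\le\tau,\ g_i\notin E}(2+|g_i|_S)^C\le C\exp\Big(C\sum_{i=1}^\tau\psi(g_i)\Big).$$
So (H1) and \eqref{E:kac} give $H(\lfloor r(w_\tau)\rfloor)<\infty$.

\emph{Many excursions.} At the return times, the right side of \eqref{E:flat} is at most $2L$. Thus $\lfloor r(w_\tau)\rfloor$ leaves boundedly many values for $\lfloor v_\tau\rfloor$, and $H(\lfloor v_\tau\rfloor)<\infty$. The vectors $y_i=\lfloor v_\tau\rfloor\circ U_{\mathcal C}^{i-1}$ are identically distributed, and
$$\|v_{\tau_k}-(y_1+\dots+y_k)\|\le k\sqrt d .$$
By \eqref{E:flat} again, $y_1+\dots+y_k$ leaves $O(k^d)$ values for $\lfloor r(w_{\tau_k})\rfloor$. Lemma \ref{L:abelian} and (H1) now give
$$H(\lfloor r(w_{\tau_k})\rfloor)=o(k).$$

By (H3) there are sets $Q'_k$ of size $e^{o(k)}$ with $\PP_{\mathcal C}(\lfloor r(w_{\tau_k})\rfloor\in Q_k')\ge1/2$. With $\PP_{\mathcal C}$-probability at least $1/2$, infinitely many of these events occur. Put $Q_n=\bigcup_{k\le n}Q_k'$, which has size $e^{o(n)}$. Since $\tau_k\ge k$, we have $Q'_k\subseteq Q_{\tau_k}$. Hence $\lfloor r(w_n)\rfloor\in Q_n$ infinitely often with probability at least $\PP(\mathcal C)/2$.
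\end{proof}

We can now give the general form of the identification theorem.

\begin{theorem}\label{T:main}
Let $\Gamma$ be a discrete subgroup of a connected, noncompact, semisimple Lie group $G$ with finite center, and let $\mu$ be a totally irreducible, contracting probability measure on $\Gamma$. If $\mu$ is radially subexponential, and in particular if it satisfies \textup{(A)} or \textup{(B)}, then $(G/P,\nu)$ is the Poisson boundary of $(\Gamma,\mu)$.

Moreover, if $(G/P,\nu)$ is not the Poisson boundary, then there is $c>0$ such that almost surely $\dist(o,w_n.o)\ge e^{cn}$ for all large $n$.
\end{theorem}

\begin{proof}
The first assertion combines Propositions \ref{P:pin}, \ref{P:B} and \ref{P:A}. If $(G/P,\nu)$ is not the Poisson boundary, then the definition of a radially subexponential measure fails for some $\epsilon>0$. Put $c=\epsilon/(2d)$, and apply this failure to the sets of integer vectors of norm at most $e^{cn}+\sqrt d$.
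\end{proof}

Theorem \ref{T:intro} and Corollary \ref{C:log} are special cases.

\section{Sharpness of the tail condition}

In this section we prove Theorem \ref{T:sharp}. Fix a free basis of $\Gamma$, with word length $|\cdot|$. The Cayley graph is a tree of degree $q+1$, where $q\ge3$. Let $\partial\Gamma$ be the space of infinite reduced words, and write $[\xi]_t$ for the prefix of length $t$ of a reduced word $\xi$. Let $\theta_D$ be the uniform measure on the sphere of radius $D$. The simple random walk has step law $\theta_1$, it first hits the sphere of radius $D$ with law $\theta_D$, and it converges to a point of $\partial\Gamma$ with the uniform law $\lambda$.

Under $\lambda$, any given letter has conditional probability at most $1/q$ given the previous letters. So if $g\in\Gamma$ is fixed and $\xi$ has law $\lambda$, the number $\kappa$ of letters of $g$ cancelled in the product $g\xi$ satisfies
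\begin{equation}\label{E:cancel}
\PP(\kappa\ge t)\le q^{-t},\qquad\EE\kappa\le\tfrac12 .
\end{equation}

Our measure will make occasional long jumps whose length is a function of their first letters. Given the limit point, the walk is then almost deterministic. We will show that two such walks, started far apart and heading to the same limit point, are confined to disjoint sets with high probability.

\subsection{Defining the measure}
For $j\ge1$ let $L_j=2^{2^j}$. A \emph{rule} is a family $\phi=(\phi_j)_{j\ge1}$ of maps
$$\phi_j:\{g\in\Gamma:|g|=L_j/2\}\to\{L_j+1,\dots,2L_j\}.$$
Given a rule and $\xi\in\partial\Gamma$, let $\pi_j(\xi)$ be the prefix of $\xi$ of length $\phi_j([\xi]_{L_j/2})$. Put also $\pi_0(\xi)=e$. For $j\ge1$ the finite set $\pi_j(\partial\Gamma)$ meets every ray from $e$, so the simple random walk hits it almost surely. Let $\mu_j$ be the law of the first point hit. Every $g\in\supp\mu_j$ satisfies $|g|=\phi_j([g]_{L_j/2})$.

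Fix $a>0$ and put
$$p_j=a\,2^{-j}\log j,\qquad n_j=\lceil 2^{j+2}/a\rceil .$$
Note that $n_j=O(\log L_j)$.

A \emph{program} is a finite or infinite sequence of pairs $(k_i,z_i)\in\ZZ_{\ge0}\times\Gamma$. We call $k_i$ the \emph{type} of the $i$-th step, and $\sum_i(k_i+|z_i|)$ the \emph{cost} of the program. For $\delta\in(0,1)$, let $\mathcal P_j$ be the set of programs of length at most $n_j$ and cost at most $\delta n_j$. The series $F(t)=\sum_{k,z}t^{k+|z|}$ converges for small $t>0$ and tends to $1$ as $t\to0$. Moreover,
$$\#\mathcal P_j\le(n_j+1)\big(F(t)\,t^{-\delta}\big)^{n_j}.$$
Choosing first $t$ and then $\delta$ small, depending only on $a$ and $q$, we arrange that
\begin{equation}\label{E:programs}
\#\mathcal P_j\le L_j^{1/10}\qquad\text{for all large }j .
\end{equation}
Next choose $\eta>0$ and $j_0\ge2$ such that
\begin{equation}\label{E:cheap}
\eta+\sum_{j\ge j_0}(j+4)p_j<\delta .
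\end{equation}
None of these constants depends on the rule. For each rule, define the probability measure
\begin{equation}\label{E:mu}
\mu=\Big(1-\eta-\sum_{j\ge j_0}p_j\Big)\delta_e+\eta\,\theta_1+\sum_{j\ge j_0}p_j\,\mu_j ,
\end{equation}
where $\delta_e$ is the Dirac mass at the identity. Its support generates $\Gamma$ as a semigroup.

For large $R$, let $j$ be least with $2L_j>R$. Then $2^j>\log_2R-1$ and $\log j\sim\log\log\log R$, so
\begin{equation}\label{E:tail}
\mu\{g:|g|>R\}\le\sum_{i\ge j}p_i=(2+o(1))\,a\,2^{-j}\log j\le2a\,\frac{\log\log\log R}{\log R}.
\end{equation}

\subsection{The program of a sample path}
Given a rule and $\xi\in\partial\Gamma$, the \emph{trajectory} of a program from $x_0\in\Gamma$ is defined by
$$x_i=x_{i-1}\,\pi_{k_i}(x_{i-1}^{-1}\xi)\,z_i .$$
Each step moves towards $\xi$ by the distance that the rule prescribes, and then makes the correction $z_i$.

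\begin{definition}
Let $J\ge1$. An infinite program is \emph{$J$-regular} if, for every $j\ge J$, its first $n_j$ steps have cost at most $\delta n_j$ and include a step of type greater than $j$. We write $\mathcal R_J(x,\xi)$ for the set of all points on trajectories of $J$-regular programs from $x$.
\end{definition}

There are only countably many finite programs, so $\mathcal R_J(x,\xi)$ depends measurably on the rule and on $\xi$.

Fix a rule, and sample independent pairs $(k_n,g_n)$ according to \eqref{E:mu}. We set $k_n=j$ if $g_n$ is drawn from the term $\mu_j$, and $k_n=0$ if it is drawn from one of the first two terms. We now allow any starting point $w_0$, and write $w_n=w_0g_1\cdots g_n$. This walk can be realized as a simple random walk observed at a nondecreasing, unbounded sequence of randomized stopping times. Hence it converges to some $\xi\in\partial\Gamma$. The point $\xi_n=w_n^{-1}\xi$ has law $\lambda$ and depends only on the increments after time $n$. Put
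$$z_n=\pi_{k_n}(\xi_{n-1})^{-1}g_n .$$
Then $(w_n)$ is the trajectory from $w_0$ of the program $(k_n,z_n)_{n\ge1}$, and this program does not depend on $w_0$.

\begin{lemma}\label{L:regular}
For every rule, the program of the walk is almost surely $J$-regular for all large $J$.
\end{lemma}

\begin{proof}
For $j\ge j_0$, the probability that $k_1,\dots,k_{n_j}$ are all at most $j$ is at most $e^{-n_jp_{j+1}}\le(j+1)^{-2}$. By the Borel--Cantelli lemma, this happens for only finitely many $j$.

To bound the cost, suppose that $k_1=j\ge j_0$, and let $\kappa$ be the number of letters of $g_1$ cancelled in $\xi_0=g_1\xi_1$. If $\kappa\le L_j/2$, then $g_1$ and $\xi_0$ share their first $|g_1|-\kappa\ge L_j/2$ letters. In this case $|\pi_j(\xi_0)|=|g_1|$, and so $|z_1|\le2\kappa$. If $\kappa>L_j/2$, then $|z_1|\le4L_j\le8\kappa$. By \eqref{E:cancel} we get $\EE(|z_1|\mid k_1=j)\le4$. If $k_1=0$, then $z_1=g_1$. Thus \eqref{E:cheap} gives $\EE(k_1+|z_1|)<\delta$.

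The sequence $(k_n,z_n)$ is a factor of an i.i.d.\ sequence, so it is stationary and ergodic. Almost surely, its first $n$ steps cost at most $\delta n$ for all large $n$.
\end{proof}

\subsection{Separating the trajectories}
We now choose the rule at random, taking all the values $\phi_j(g)$ independent and uniform.

\begin{proposition}\label{P:separate}
Let $\xi$ have law $\lambda$ and be independent of the random rule. For fixed $J\ge1$ and $z\in\Gamma$,
$$\lim_{D\to\infty}\PP\big(\mathcal R_J(e,\xi)\cap\mathcal R_J([\xi]_Dz,\xi)\ne\emptyset\big)=0 .$$
\end{proposition}

\begin{proof}
Put $x_0=e$ and $x_0'=[\xi]_Dz$. Say that two programs of lengths $m,m'\ge0$ \emph{collide} if their trajectories from $x_0$ and $x_0'$ satisfy
$$x_m=x'_{m'}\qquad\text{and}\qquad x_i\ne x'_{i'}\ \text{ for all } i<m,\ i'<m'.$$
The \emph{level} of the pair is the largest type occurring in either program, or $0$ if both are empty.

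\emph{Reduction to one level.} Suppose that the two sets in the statement meet. Taking a meeting with $m+m'$ minimal, we find initial segments of two $J$-regular programs that collide. Let $j$ be their level, and let $j'=\max(j,J)$. Regularity forces $m,m'<n_{j'}$, so both segments belong to $\mathcal P_{j'}$. Adding up the lengths of all their steps gives
$$D-|z|\le|x_0'|\le2n_{j'}(2L_{j'}+1).$$
For large $D$, this implies $j'=j$ and $L_j^2\ge2D$.

Let $\mathcal M_j$ be the event that some pair in $\mathcal P_j\times\mathcal P_j$ of level $j$ collides. We will show that
\begin{equation}\label{E:level}
\PP(\mathcal M_j)\le L_j^{-1/4}
\end{equation}
whenever $L_j^2\ge2D$ and $j$ exceeds a threshold independent of $D$. Summing over these $j$ then proves the proposition. Write $L=L_j$.

\emph{Independence of the jump lengths.} Call $\xi$ \emph{good} if its subwords $[\xi]_t^{-1}[\xi]_{t+L/4}$, for $0\le t\le L^2$, are pairwise distinct. Two given ones coincide with probability at most $q^{-L/4}$, since each letter of the later one must repeat an earlier letter of $\xi$. Hence
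\begin{equation}\label{E:good}
\PP(\xi\text{ is not good})\le(L^2+1)^2q^{-L/4}.
\end{equation}
From now on we condition on a good $\xi$ and on all $\phi_i$ with $i\ne j$.

Define the \emph{height} of $x\in\Gamma$ by $\beta(x)=\lim_{t\to\infty}(t-|x^{-1}[\xi]_t|)$. This function is $1$-Lipschitz, it increases by $1$ along each edge pointing towards $\xi$, and $\beta([\xi]_t)=t$. Let $V$ be the set of points that have height at most $L^2-L/4$ and lie within distance $L/4$ of the ray from $e$ to $\xi$.

The map $x\mapsto[x^{-1}\xi]_{L/2}$ is injective on $V$. Indeed, for $x\in V$ we have $x[x^{-1}\xi]_{L/4}=[\xi]_t$, where $t=\beta(x)+L/4\le L^2$. As $\xi$ is good, the second half of the word $[x^{-1}\xi]_{L/2}$ determines $t$, and its first half then determines $x$. It follows that the variables
$$\Phi(x):=\phi_j([x^{-1}\xi]_{L/2}),\qquad x\in V,$$
are independent and uniform on $\{L+1,\dots,2L\}$.

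\emph{One pair of programs.} Fix a pair in $\mathcal P_j\times\mathcal P_j$ of level $j$. Moving towards $\xi$ does not increase the distance to the ray. So, whatever $\phi_j$ is, both trajectories stay within $n_j+|z|$ of the ray, at heights at most $D+|z|+n_j(2L+1)$. For large $j$ they therefore stay in $V$.

A step of type $j$ from $x$ raises the height by $\Phi(x)$, up to the length of its correction. A step of smaller type changes the height by at most $2L_{j-1}=2\sqrt L$ plus the length of its correction. Put
$$\Delta=2n_j(2\sqrt L+1)+|z|=O(\sqrt L\log L),$$
so that $\Delta<L$ for large $j$. Between the starting points of two steps of type $j$ on the same trajectory, the height rises by at least $L-\Delta$, so these points are distinct. If the programs collide, then the starting points of all steps of type $j$, on both trajectories together, are distinct. In that case the final heights also agree, which gives
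\begin{equation}\label{E:balance}
\Big|\sum_{i:\,k_i=j}\Phi(x_{i-1})-\sum_{i:\,k'_i=j}\Phi(x'_{i-1})-D\Big|\le\Delta .
\end{equation}

Run the first program and then the second, revealing a value of $\Phi$ only when a step needs it. Stop just before the last step of type $j$ in this order. At that moment we know the starting point $x$ of this step, and every term of \eqref{E:balance} except the one contributed by this step. If $\Phi(x)$ has already been revealed, then two starting points coincide and there is no collision. Otherwise $\Phi(x)$ is conditionally uniform on $L$ values, of which at most $2\Delta+1$ satisfy \eqref{E:balance}. So the pair collides with probability at most $(2\Delta+1)/L$.

Together with \eqref{E:programs} and \eqref{E:good}, this yields
$$\PP(\mathcal M_j)\le(L^2+1)^2q^{-L/4}+L^{1/5}\,\frac{2\Delta+1}{L}=O(L^{-3/10}\log L),$$
which proves \eqref{E:level}.
\end{proof}

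\begin{proof}[Proof of Theorem \ref{T:sharp}]
Take $a=c/3$. Since $\ell(g)$ is at most a constant times $|g|$, the estimate \eqref{E:tail} gives the required tail bound for every rule.

By Lemma \ref{L:regular}, we can fix $J$ such that the program of the walk is $J$-regular with probability at least $9/10$, after averaging over the random rule. For a rule $\phi$ and $x\in\Gamma$, let $\PP_x^\phi$ be the law of the corresponding walk started at $x$, and let $\xi$ be its limit point. Define
$$h_\phi(x)=\PP^\phi_x\big(w_n\in\mathcal R_J(e,\xi)\text{ for all large }n\big).$$
The event is invariant under the time shift, so $h_\phi$ is a bounded $\mu$-harmonic function. By the choice of $J$, the average of $h_\phi(e)$ over the rule is at least $9/10$.

Now start the walk at an independent point $w_0$ of law $\theta_D$. Since $\theta_D*\lambda=\lambda$, the limit $\xi=w_0\xi_0$ has law $\lambda$ for every rule. In particular it is independent of the rule. By \eqref{E:cancel}, with probability at least $9/10$ at most two letters of $w_0$ are cancelled in $w_0\xi_0$, and then $w_0=[\xi]_Dz$ with $|z|\le4$. If in addition the program is $J$-regular, the whole path lies in $\mathcal R_J([\xi]_Dz,\xi)$. Applying Proposition \ref{P:separate} to the finitely many $z$ with $|z|\le4$, we obtain
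$$\limsup_{D\to\infty}\ \EE\sum_x\theta_D(x)h_\phi(x)\le\frac2{10},$$
where the expectation is over the rule. We can therefore fix $D$ and a rule $\phi$ such that
\begin{equation}\label{E:gap}
h_\phi(e)>\sum_x\theta_D(x)h_\phi(x).
\end{equation}
Let $\mu$ be the measure \eqref{E:mu} for this rule.

Let $\nu$ be the $\theta_1$-stationary measure on $G/P$. Each $\mu_j$, and also $\theta_D$, is the law of the simple random walk at a finite stopping time. By optional stopping, $\mu_j*\nu=\nu$ and $\theta_D*\nu=\nu$. Thus $\nu$ is $\mu$-stationary, and by the uniqueness in Theorem \ref{T:GR} it is the hitting measure of $\mu$. Since $\theta_D*\nu=\nu$, every Poisson integral $h(x)=\int f\,dx\nu$ satisfies $h(e)=\sum_x\theta_D(x)h(x)$. By \eqref{E:gap}, the bounded $\mu$-harmonic function $h_\phi$ is not of this form. Hence $(G/P,\nu)$ is not the Poisson boundary of $(\Gamma,\mu)$.
\end{proof}

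\end{document}
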